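\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\setlist[enumerate]{itemsep=0pt,parsep=0pt,label=(\arabic*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\FF{\mathbb F}\def\ZZ{\mathbb Z}\def\PP{\mathbb P}\def\BB{\mathbb B}\def\VV{\mathbb V}
\def\Qp{\mathbb Q_p}\def\GQ{G_{\mathbb Q_p}}\def\rhobar{\overline\rho}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cH{\mathcal H}\def\cI{\mathcal I}\def\cK{\mathcal K}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cZ{\mathcal Z}
\def\fm{\mathfrak m}\def\fd{\mathfrak d}\def\fj{\mathfrak j}\def\ft{\mathfrak t}
\def\wD{\widetilde{\mathbf D}}\def\wE{\widetilde{\mathbf E}}\def\wot{\mathbin{\widehat\otimes}}
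\def\Hom{\operatorname{Hom}}\def\End{\operatorname{End}}\def\Ext{\operatorname{Ext}}
\def\Tor{\operatorname{Tor}}\def\GL{\operatorname{GL}}\def\SL{\operatorname{SL}}
\def\Ind{\operatorname{Ind}}\def\Spd{\operatorname{Spd}}\def\Div{\operatorname{Div}}
\def\gr{\operatorname{gr}}\def\pd{\operatorname{pd}}\def\Res{\operatorname{Res}}
\def\diag{\operatorname{diag}}\def\Coker{\operatorname{Coker}}
\def\JL{\mathrm{JL}}\def\Nr{\mathrm{Nr}}\def\Sp{\mathrm{Sp}}

\title{Extensions and deformations in the mod $p$ Jacquet-Langlands correspondence over $\Qp$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p\ge5$ and let $D$ be the quaternion division algebra over $\Qp$. For every unobstructed two-dimensional mod $p$ Galois representation of $\Qp$, with no genericity hypothesis, we determine the Yoneda algebra of the $D^\times$-representation given by Scholze's functor, and we identify its universal deformation ring with a Galois deformation ring. We also compute the extension groups between any two of these representations. The proofs are local. They rest on a comparison of the functors of Scholze and Colmez, obtained by modifying a vector bundle at two points of the Fargues-Fontaine curve in either order.
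\end{abstract}

\tableofcontents

\section{Introduction}

Let $p\ge5$ be a prime and let $D$ be the quaternion division algebra over $\Qp$. To a smooth mod $p$ representation $\pi$ of $\GL_2(\Qp)$, Scholze \cite{Sch18} attaches representations
\[
\cS^i(\pi)=H^i_{\mathrm{\acute et}}(\PP^1_{\mathbb C_p},\cF_\pi)
\]
of $\GQ\times D^\times$, where $\GQ$ is the absolute Galois group of $\Qp$. They have been studied in \cite{Lud17,Pas22,DPS23,HM22,HW24a,HW24b,Tan26}. This paper concerns their extensions and deformations.

Let $\FF$ be a large enough finite field of characteristic $p$, and let $\omega$ be the mod $p$ cyclotomic character. For a continuous $\rhobar:\GQ\to\GL_2(\FF)$, the mod $p$ Langlands correspondence gives a representation $\pi(\rhobar)$ of $\GL_2(\Qp)$ with central character $\zeta=\det(\rhobar)\omega^{-1}$. Call $\rhobar$ generic if, up to twist, its restriction to inertia is $\omega_2^{r+1}\oplus\omega_2^{p(r+1)}$ with $2\le r\le p-3$, or an extension of $1$ by $\omega^{r+1}$ with $1\le r\le p-4$. Hu and Wang \cite[Theorems 1.2, 1.3]{HW24b} proved, in a range containing the generic one, that
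\begin{equation}\label{eq:JL}
\cS^1(\pi(\rhobar))\cong\rhobar(-1)\boxtimes\JL(\rhobar)
\end{equation}
for a representation $\JL(\rhobar)$ of $D^\times$, and that $\cS^2$ kills generic supersingular representations. Tang \cite[Theorem 1.1]{Tan26} showed that for generic $\rhobar$ the self-extension groups of $\JL(\rhobar)$ have dimensions $1,3,3,0,\dots$. He attributes the case of degree zero to Hu and Pa\v sk\=unas.

We replace genericity by the condition that $\rhobar$ is \emph{unobstructed}, that is, $H^2(\GQ,\operatorname{ad}\rhobar)=0$. This excludes only the representations $\left(\begin{smallmatrix}\chi&*\\0&\chi\omega\end{smallmatrix}\right)$, split or not. An unobstructed $\rhobar$ falls into one of two cases:
\begin{enumerate}[label=(\alph*)]
\item $\rhobar^{\rm ss}$ is not of the form $\chi\oplus\chi\omega$;
\item $\rhobar$ is a nonsplit extension $\left(\begin{smallmatrix}\chi\omega&*\\0&\chi\end{smallmatrix}\right)$.
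\end{enumerate}
We write $\rhobar\sim\rhobar'$ if both are in case (a) and have the same semisimplification, or both are in case (b) and are isomorphic.

Let $\cO$ be the ring of integers of a finite extension of $\Qp$, with uniformizer $\varpi$ and residue field $\FF$. Fix a continuous lift $\widetilde\zeta:\Qp^\times\to\cO^\times$ of $\zeta$. Let $R_{\rhobar}$ be the deformation ring of the trace of $\rhobar$ in case (a), and of $\rhobar$ in case (b), with determinant $\widetilde\zeta$ times the cyclotomic character. It is isomorphic to $\cO[[x_1,x_2,x_3]]$, and it is the usual deformation ring whenever $\rhobar$ has scalar endomorphisms. Let $\ft$ be the tangent space of $R_{\rhobar}/\varpi$.

\begin{theorem}[Theorem~\ref{thm:JL}]\label{thm:main}
Let $\rhobar$ be unobstructed.
\begin{enumerate}
\item We have $\cS^i(\pi(\rhobar))=0$ for $i\ne1$, and \eqref{eq:JL} holds for an admissible representation $\JL(\rhobar)$ which depends only on the $\sim$-class of $\rhobar$. Its dual is Cohen-Macaulay of grade $2$ and essentially self-dual.
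\item There is an isomorphism of graded algebras
\[
\Ext^\bullet_{D^\times,\zeta}(\JL(\rhobar),\JL(\rhobar))\cong
{\textstyle\bigwedge^\bullet\ft\big/\bigwedge^3\ft}.
\]
In particular, the dimensions are $1,3,3,0,\dots$.
\item If $\rhobar'$ is unobstructed, $\det\rhobar'=\det\rhobar$ and $\rhobar'\not\sim\rhobar$, then
\[
\dim_\FF\Ext^i_{D^\times,\zeta}(\JL(\rhobar),\JL(\rhobar'))=
\begin{cases}1,&i=2,\\0,&i\ne2.\end{cases}
\]
\end{enumerate}
\end{theorem}

Extension groups are taken among smooth representations with central character $\zeta$. The theorem covers every irreducible $\rhobar$, so $\cS^2$ kills every supersingular representation. It also covers the $\rhobar$ with scalar semisimplification. The algebra structure in (2), and part (3), are new for generic $\rhobar$ as well. For obstructed $\rhobar$, \cite{HW24b} defines $\JL(\rhobar)$ by a different formula, and we make no claim about it.

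Since $\JL(\rhobar)$ has scalar endomorphisms, it has a universal deformation ring $R_{\JL(\rhobar),\widetilde\zeta}$, which a priori is noncommutative. For generic $\rhobar$, \cite[Theorem 1.2]{Tan26} shows that this ring is commutative provided that it surjects onto $\cO[[x_1,x_2,x_3]]$. We remove both hypotheses and identify the ring.

\begin{theorem}[Theorem~\ref{thm:JL}]\label{thm:main-def}
If $\rhobar$ is unobstructed, then $R_{\JL(\rhobar),\widetilde\zeta}\cong R_{\rhobar}$.
\end{theorem}

We outline the proof. The method of \cite{Tan26} starts from the graded module of $\JL(\rhobar)^\vee$, computed in \cite{HW24a} under a genericity hypothesis. We use neither that module nor the computations of \cite{Tan26}. Instead we apply $\cS^1$ to the universal family $\Pi$ of $\GL_2(\Qp)$-representations over $A=R_{\rhobar}/\varpi$. After removing the Galois action and dualizing, we obtain a projective $D^\times$-module $M$, flat over $A$, with fibre $\JL(\rhobar)^\vee$. The central result (Proposition~\ref{prop:selfdual}) is that, up to a twist,
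\[
M\wot_{D^\times}M\cong\ker(A\wot A\to A).
\]
The numbers $3,3,1$ are the Betti numbers of this ideal.

To prove this, we consider the space of $2\times2$ matrices of sections of $\cO(1)$ whose determinant vanishes at two given points of the Fargues-Fontaine curve. An ordering of the two points divides this space into two strata. The open stratum computes the tensor product above, and the closed stratum computes Colmez's functor (Theorem~\ref{thm:triangles}). The space itself does not depend on the ordering. Hence the difference between the two contributions is supported on the diagonal of $\operatorname{Spec}(A\wot A)$, apart from an error in codimension four. A depth argument removes the error.

Several ingredients have well-known sources. The commutation of modifications at distinct points goes back to Drinfeld and is central to \cite{FS21}. The six functors are those of Mann and Hansen-Mann \cite{Man22,HM22}. Lemma~\ref{lem:disc} is a form of the Amice transform, analogous to the $\ell$-adic Fourier transform of \cite{AL21}. The mirabolic model is due to Colmez, and the quotient in Lemma~\ref{lem:PS} is that of Ludwig \cite{Lud17}. The depth argument is in the spirit of \cite{BKR01}.

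\section{Notation and preliminaries}

Smooth $\FF$-representations of $G=\GL_2(\Qp)$ and of $D^\times$ have central character $\zeta$. Unadorned tensor products of $\FF$-modules are over $\FF$, and $(\cdot)^\vee$ is the Pontryagin dual. Class field theory sends $p$ to a geometric Frobenius. Our assertions can be checked after a finite extension of $\FF$, and we make such extensions freely.

\subsection{Quaternionic notation}

Put $\Gamma=D^\times/\Qp^\times$. Let $\Gamma_1$ be the image of $1+\varpi_D\cO_D$, and let $\Lambda=\FF[[\Gamma_1]]$, with maximal ideal $\fm_D$. The group $\Gamma_1$ is a pro-$p$ Poincar\'e group of dimension $3$, and its index in $\Gamma$ is prime to $p$. We identify it with the norm one subgroup of $1+\varpi_D\cO_D$. Let $H\cong\FF_{p^2}^\times$ be the group of Teichm\"uller units and let $\alpha$ be its character $a\mapsto a^{p-1}$. By \cite[\S2.2, 2.3]{HW24b}, $\gr_{\fm_D}\Lambda$ is generated by two $H$-eigenvectors $y,z$ with characters $\alpha,\alpha^{-1}$, and $h=[y,z]$ is central.

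A \emph{compact module} will mean the dual of a smooth representation of $D^\times$. We write $\pd$ for its projective dimension, which can be computed over $\Lambda$ and is at most $3$. For compact modules $Y_1,Y_2$, put
\[
Y_1\circ Y_2=\bigl(Y_1\wot Y_2\otimes(\zeta\circ\Nr)\bigr)_\Gamma ,
\]
and let $\Tor_j^\Gamma(Y_1,Y_2)$ be the derived functors. If $X$ is finitely generated and Cohen-Macaulay of grade $2$, put $X^*=\Ext^2_\Lambda(X,\Lambda)\otimes(\zeta^{-1}\circ\Nr)$. We call $X$ essentially self-dual if $X^*\cong X$. Dualizing a finite projective resolution of $X$ gives, naturally in $Y$,
\begin{equation}\label{eq:hom-tensor}
R\Hom_{D^\times,\zeta}(X,Y)\cong(X^*\circ^LY)[-2].
\end{equation}

\begin{lemma}\label{lem:detect}
Let $Q'$ be a nonzero projective compact module, isomorphic to its twist by $\eta\circ\Nr$ for every quadratic character $\eta$ of $\Qp^\times$. Let $Z$ be a closed submodule of a compact module $Y$ with $\pd Y\le2$. If $Z\circ Q'=0$, then $Z=0$.
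\end{lemma}

\begin{proof}
The hypothesis implies that some irreducible module, together with all its quadratic twists, is not a subquotient of $Z$. Two irreducible modules containing the same character of $H$ differ at most by the unramified quadratic twist. Also $\omega^{(p-1)/2}\circ\Nr$ restricts to $\alpha^{(p+1)/2}$ on $H$. Thus, among the $p+1$ characters of $H$ allowed by the central character, two of the form $\chi$ and $\chi\alpha^{(p+1)/2}$ are absent from $Z$.

Suppose $Z\ne0$, and let $Z'$ be the $\Lambda$-submodule generated by an $H$-eigenvector. Put $m=(p-1)/2$. The two absent characters force $y^m=z^m=0$ on $\gr Z'$. If $yv=0$, then $0=y^mz^mv=m!\,h^mv$. So $h^m$ kills $\ker y$, and by induction $h^{mj}$ kills $\ker y^j$. Hence $y,z,h$ are all nilpotent on $\gr Z'$, and $Z'$ is finite-dimensional. This gives $\Hom_\Lambda(\FF,Y)\ne0$, which is impossible since $\pd Y\le2$ and $\Ext^j_\Lambda(\FF,\Lambda)=0$ for $j\le2$.
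\end{proof}

\subsection{Families of representations of \texorpdfstring{$\GL_2(\Qp)$}{GL2(Qp)}}

Let $B\supset P\supset U$ be the upper triangular Borel subgroup, the subgroup $\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)$ and the unipotent radical. Put $K=\GL_2(\ZZ_p)$. Let $\mathbf V$ be Colmez's exact covariant functor \cite{Col10}, extended to locally finite representations, so that $\mathbf V(\pi(\rhobar))=\rhobar$. Put $\VV=\mathbf V(-1)$.

Let $C=\mathbb C_p$ and let $G_\infty$ be the Galois group of $\Qp(\mu_{p^\infty})$. Put $\wE^+=\cO_{C^\flat}^{G_\infty}=\FF_p[[\xi^{1/p^\infty}]]$. For a discrete Galois module $V$ over $\FF$, put
\[
\wD(V)=(V\otimes_{\FF_p}C^\flat)^{G_\infty},\qquad
\wD^+(V)=(V\otimes_{\FF_p}\cO_{C^\flat})^{G_\infty}.
\]
The group $P$ acts on both: $u\in U\cong\Qp$ acts by $(1+\xi)^u$, the element $\diag(p,1)$ by Frobenius, and $\diag(\ZZ_p^\times,1)$ through $\GQ/G_\infty$.

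Let $\rhobar$ be unobstructed. In case (a), let $\widetilde N$ be the projective envelope of the sum of the duals of the irreducible representations in the block of $\pi(\rhobar)$. It is taken in the category dual to locally finite $\cO$-torsion representations with central character $\widetilde\zeta$. Put $\widetilde E=\End(\widetilde N)$. In case (b), let $\widetilde N$ be the deformation of $\pi(\rhobar)^\vee$ to $R_{\rhobar}$ from \cite[\S6.2]{Pas15}, and put $\widetilde E=R_{\rhobar}$. In both cases put
\[
A=R_{\rhobar}/\varpi,\qquad E=\widetilde E/\varpi,\qquad
\Pi=(\widetilde N/\varpi)^\vee,\qquad L=\VV(\Pi)^\vee,
\]
and let $\fm$ be the maximal ideal of $A$. We call $\Pi$ the \emph{family} of $\rhobar$. Families are indexed by the $\sim$-classes. The \emph{basic representations} of $\Pi$ are its irreducible subquotients in case (a), and $\pi(\rhobar)=\Pi[\fm]$ in case (b).

If $\pi$ is Cohen-Macaulay of dimension one, let $\pi^*$ be its first higher smooth dual \cite{Koh17}, twisted by $\zeta\circ\det$.

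\begin{proposition}\label{prop:family}
Every family has the following properties.
\begin{enumerate}
\item The ring $\widetilde E$ is finite over its central subring $R_{\rhobar}$, and $\widetilde N$ is flat over $R_{\rhobar}$. The representation $\Pi[\fm]$ is a finite successive extension of basic representations. Moreover $\Pi^{\SL_2(\Qp)}=0$, and $\Pi$ is injective among $K$-representations with its central character.
\item The $A$-module $L$ is nonzero, finite and free, and $\End_{E[\GQ]}(L)=A$. Put $d=\det(\rhobar(-1)^\vee)$. For $w\in\GQ$, the operator $w+d(w)w^{-1}$ acts on $L$ as a scalar $t(w)\in A$ lifting the trace of $\rhobar(-1)^\vee$. In case (a), the $t(w)$ generate $A$ topologically. In case (b), $L$ is the universal deformation of $\rhobar(-1)^\vee$ with determinant $d$ in characteristic $p$.
\item There is a nonzero $f\in\fm$ such that $\Pi[f]$ is admissible.
\item There is an $E[P]$-isomorphism $\Pi\cong\wD/\wD^+$, where $\wD,\wD^+$ are attached to $\mathbf V(\Pi)$.
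\item A basic representation $\pi$ is Cohen-Macaulay of dimension one, and $\pi^*$ is a basic representation of some family.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1) and (2) in case (a), see \cite[Theorem 1.5, Corollary 3.12 and \S\S6, 8, 9]{Pas13} and \cite[Corollary 3.10]{EP10}. For case (b), see \cite[\S\S5, 6.2]{Pas15} and \cite[Appendix A]{BD20}. The formula for $\End_{E[\GQ]}(L)$ can be checked over the fraction field of the normal domain $A$. Over that field the image of the Galois group algebra is central simple, and $E$ is its commutant.

The same references give (3) in case (b). In case (a), let $\sigma$ be a Serre weight. Then $\Hom_K(\sigma,\Pi)=\Hom_G(\text{c-}\Ind\sigma,\Pi)$ is a torsion module over the Hecke algebra $\FF[T_p]$. Its socle is finite-dimensional, because each $\text{c-}\Ind\sigma/(T_p-\lambda)$ has finite length and only finitely many of them meet the block. Its dual, which is finitely generated over $A$, therefore has dimension at most one. Choose $f$ outside the non-maximal primes in the supports of these finitely many modules. Then $\Pi[f]$ has finite $K$-socle, so it is admissible.

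For (4), let $\pi\subset\Pi$ have finite length. By \cite[\S III]{CD14}, there is a functorial $P$-map from the module $\wD/\wD^+$ of $\mathbf V(\pi)$ to $\pi/\pi^{\SL_2(\Qp)}=\pi$, with finite-dimensional kernel and cokernel. The group $U$ acts trivially on finite-dimensional smooth $P$-representations, and $(\wD/\wD^+)^U=0$. So the map is injective. In the limit over $\pi$, the cokernel is a quotient of $\Pi_U$. This is zero because $\Pi$ is injective over $U\cap K$.

In case (a), (5) follows from \cite[Proposition 5.4 and Theorem 5.13]{Koh17}. In case (b), let $\Sp$ be the Steinberg representation. By \cite[\S5]{Koh17}, $\Sp^*$ is the nonsplit extension of $\Ind_B^G(\omega\otimes\omega^{-1})$ by the trivial representation. The $\pi(\rhobar)$ in case (b) are exactly the twists of the nonsplit extensions
\[
0\longrightarrow\Sp\longrightarrow\pi\longrightarrow\Sp^*\longrightarrow0,
\]
see \cite[\S VII.4]{Col10} and \cite[\S6.2]{Pas15}. This class is stable under the exact involution $(\cdot)^*$.
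\end{proof}

\subsection{Scholze's functor on a family}

Write $R\cS(\pi)=R\Gamma_{\mathrm{\acute et}}(\PP^1_C,\cF_\pi)$. The functors $\cS^i$ commute with filtered colimits, preserve admissibility and vanish for $i>2$. Also $\cS^0(\pi)=0$ if $\pi^{\SL_2(\Qp)}=0$; see \cite{Sch18}. They preserve the central character and, as functors to $D^\times$-representations, carry twists by $\eta\circ\det$ to twists by $\eta\circ\Nr$ \cite[Lemmas 7.3, 7.4]{DPS23}.

By \cite[Theorem 1.2]{HM22}, $R\cS$ commutes with derived smooth duality up to a shift by $2$. We use two consequences, for $\pi$ Cohen-Macaulay of dimension one.
\begin{enumerate}[label=(D\arabic*)]
\item $H^i(\Gamma_1,R\cS(\pi))$ is dual to $H^{4-i}(\Gamma_1,R\cS(\pi^*))$. This uses Poincar\'e duality for $\Gamma_1$.
\item If $R\cS(\pi)$ and $R\cS(\pi^*)$ are concentrated in degree one, then $\cS^1(\pi)^\vee$ is Cohen-Macaulay of grade $2$, and $(\cS^1(\pi)^\vee)^*\cong\cS^1(\pi^*)^\vee$.
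\end{enumerate}

\begin{proposition}\label{prop:projective}
For a family $\Pi$, the complex $R\cS(\Pi)$ is concentrated in degree one, and $Q=\cS^1(\Pi)^\vee$ is projective. The complex $Q\otimes^L_A\FF$ is represented by finite free $\Lambda$-modules in homological degrees $0,1,2$.
\end{proposition}

\begin{proof}
Let $\pi$ be basic. Since $\cS^0(\pi)=\cS^0(\pi^*)=0$, (D1) shows that $R\Gamma(\Gamma_1,R\cS(\pi))$ lies in degrees $1,2,3$. It is finite-dimensional by admissibility. The same then holds for $\Pi[\fm]$.

Let $F=R\Gamma(\Gamma_1,R\cS(\Pi))^\vee$. By flatness, $F\otimes^L_A\FF$ is dual to $R\Gamma(\Gamma_1,R\cS(\Pi[\fm]))$. So $F$ is represented by finite free $A$-modules in homological degrees $1,2,3$. As $\Pi[f]$ is admissible, $F\otimes_A^LA/f$ has finite-dimensional homology. The homology of $F$ is therefore supported in codimension at least two. By the acyclicity lemma, it is concentrated in degree one.

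The $i$-th term of a minimal $\Gamma_1$-injective resolution of $R\cS(\Pi)$ has socle $H^i(\Gamma_1,R\cS(\Pi))$. So this resolution has a single term, in degree one. The last assertion follows from the first paragraph, since $Q\otimes_A^L\FF$ is dual to $R\cS(\Pi[\fm])[1]$.
\end{proof}

\section{Modifications at two points}

\subsection{Sheaves}

We work over $k=\overline{\FF}_p$ and refer to \cite[Chapters II, III]{FS21} for vector bundles on the Fargues-Fontaine curve. In this section $\cO$ denotes a structure sheaf. Let $\BB$ be the sheaf of sections of $\cO(1)$, so that $\Div^1=(\BB\setminus0)/\Qp^\times$. For perfectoid $S$ there is a $\Qp$-linear isomorphism $s\mapsto[s]$ from $\BB(S)$ to $1+\cO(S)^{\circ\circ}$. The coordinate $\xi=[s]-1$ identifies $\BB\setminus0$ with $\operatorname{Spa}k((\xi^{1/p^\infty}))$.

A discrete Galois module $W$ and a divisor $x:S\to\Div^1$ give an \'etale sheaf $W_x$ on $S$. Let $\infty\in\Div^1(C)$ be the canonical point and put
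\[
T=(\Div^1\times\Spd C)\setminus\{\infty\}.
\]
Over $T$ we have two disjoint divisors: the constant one $\infty$ and the tautological one $x$.

\begin{lemma}\label{lem:ff}
The functor $W\mapsto W_x$ to sheaves on $T$ is exact and fully faithful.
\end{lemma}

\begin{proof}
The cover of $\Div^1\times\Spd C$ attached to a finite extension of $\Qp$ is a quotient of a punctured open disc. The preimage of $\infty$ in this disc is a closed set of classical points, whose complement is connected. So the corresponding cover of $T$ is connected. A global section of $W_x$ takes values in one Galois orbit, which is finite and hence must be a point. Thus $H^0(T,W_x)=W^{\GQ}$. Apply this to $\Hom(W',W)$ with $W'$ finite, and pass to the limit.
\end{proof}

For a small v-stack $Z$ over $\Spd C$, let $\cD(Z)$ be the category of $\FF$-modules in Mann's category $\cD^a_\square(\cO^+_Z/p)^\varphi$ of solid almost $\varphi$-modules. We use the following facts from \cite[\S3]{Man22} and \cite{HM22}.
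\begin{enumerate}[label=(F\arabic*)]
\item There are functors $f_!$ for the maps below, which involve finite-dimensional partially proper diamonds and their quotients by $p$-adic Lie groups. They are compatible with composition, base change, colimits and forgetting $\varphi$, and they satisfy the projection and K\"unneth formulas. One has $f_!=f_*$ for proper $f$. For the classifying stack of a compact group without $p$-torsion, $f_!$ is group cohomology. For the inclusion of a closed subgroup, it is compact induction.
\item The functor $\cF\mapsto\cF\otimes_{\FF_p}\cO^+/p$ embeds complexes of overconvergent \'etale sheaves fully faithfully in $\cD(Z)$. We omit it from the notation. Its image is stable under cones, and membership in the image is v-local.
\end{enumerate}
A closed generalizing subset and its open complement give the usual excision triangle. This can be checked on totally disconnected spaces, where the open set is a union of open and closed subsets.

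For a divisor $x'$ over $S$, let $\cM_{x'}$ be the sheaf of injections $\iota:\cO^2\to\cO(1/2)$ whose determinant has divisor $x'$. An element $(g,d)\in G\times D^\times$ acts by $\iota\mapsto d\iota g^{-1}$. This sheaf is a $G$-torsor over the projective line $\PP_{x'}=\PP(\cO(1/2)|_{x'})$. It is the Lubin-Tate tower with its period map \cite{SW13}, and its dependence on $x'$ gives the Galois action on $\cS^i$.
\begin{enumerate}[label=(F\arabic*),start=3]
\item For $\pi$ locally admissible, the $!$-pushforward of $\cF_\pi$ along $\PP_{x'}\to S$ is a complex of \'etale sheaves with cohomology $\cS^i(\pi)_{x'}$.
\end{enumerate}
For $x'=\infty$, this is the primitive comparison theorem of \cite{Sch18,HM22}. In general, $x'$ is v-locally the pullback of $\infty$ by a second map $S\to\Spd C$. The comparison holds modulo all powers of the pseudouniformizer given by that map, by d\'evissage. By the projection formula it therefore holds modulo any pseudouniformizer of $S$.

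\begin{lemma}\label{lem:PS}
The group $\GQ$ acts on $\cS^i(\Ind_B^G(\chi_1\otimes\chi_2))$ through $\chi_2$.
\end{lemma}

\begin{proof}
The sheaf $\cF_\pi$ is the pushforward of the rank one sheaf on $\cM_x/B$ defined by $\chi_1\otimes\chi_2$. A nonzero section of $\cO(1/2)$ spans a subbundle with quotient $\cO(1)$. Hence $\iota\mapsto(\iota(e_1),\det\iota)$ identifies $\cM_x/U$ with the sheaf of pairs consisting of a nonzero section of $\cO(1/2)$ and a section of $\cO(1)$ with divisor $x$. The element $\diag(t_1,t_2)$ acts on such a pair by $(t_1^{-1},(t_1t_2)^{-1})$.

Thus $\cM_x/B=Y\times T$ with $Y$ independent of $x$. Since $\chi_1(t_1)\chi_2(t_2)=(\chi_1/\chi_2)(t_1)\chi_2(t_1t_2)$, the rank one sheaf is the external product of a sheaf on $Y$ with $(\chi_2)_x$. By base change and (F3), the sheaf $(\cS^i(\pi)\otimes\chi_2^{-1})_x$ is constant. Now apply Lemma~\ref{lem:ff}.
\end{proof}

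\subsection{The open disc and Colmez's functor}

In this subsection $S$ is totally disconnected over $\Spd C$, and $\cA=\cO^+(S)/p$. Isomorphisms of $\cA$-modules are understood in the almost sense.

\begin{lemma}\label{lem:disc}
The $!$-pushforward of $\cO^+/p$ along $\BB_S\to S$ is $C_c^\infty(\Qp,\cA)[-1]$, functorially in $S$. Let $c\in\BB(S)$ and $\lambda\in\Qp^\times$. Pullback by $s\mapsto s+c$, pullback by $s\mapsto\lambda s$, and Frobenius send a function $\phi(y)$ respectively to
\[
[c]^{-y}\phi(y),\qquad\omega(\lambda)^{-1}\phi(y/\lambda),\qquad\phi(y/p)^p.
\]
\end{lemma}

\begin{proof}
The space $\BB_S$ is the perfectoid open unit disc with coordinate $\xi$. The pushforward is the colimit, as $r\to1$, of the fibres of
\[
R\Gamma(|\xi|\le r',\cO^+/p)\longrightarrow R\Gamma(r\le|\xi|\le r',\cO^+/p),
\]
where $r<r'<1$ and the choice of $r'$ is immaterial. Both spaces are affinoid perfectoid. So the fibre is the module of polar parts, placed in degree one, and the colimit is $\bigoplus_j\cA\,\xi^{-j}$, summed over the positive $j\in\ZZ[1/p]$.

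Put $\xi_n=\xi^{1/p^n}$. For a Laurent series $f$ in $\xi_n$ and $y\in p^{-n}\ZZ_p$, put
\[
\widehat f(y)=\Res\Bigl(f\cdot(1+\xi_n)^{p^ny}\frac{d\xi_n}{1+\xi_n}\Bigr).
\]
The residue of $g(\xi_n)(1+\xi_{n+1})^{m-1}d\xi_{n+1}$ is zero for $0<m<p$, and equals that of $g(\xi_n)d\xi_n$ for $m=p$. So replacing $n$ by $n+1$ extends $\widehat f$ by zero. The transform of $\xi_n^{-1-j}$ is $\binom{p^ny-1}{j}$. By Mahler's theorem, $f\mapsto\widehat f$ is an isomorphism from polar parts to $C_c^\infty(\Qp,\cA)$.

The residue is invariant under changes of coordinate on the disc. Translation by $c$ multiplies $1+\xi_n$ by $[c]^{1/p^n}$, and $\lambda\in\ZZ_p^\times$ raises it to the power $\lambda$. This gives the formulas in these two cases. Multiplication by $p$ replaces $\xi_n$ by $\xi_{n-1}$. Frobenius does the same and also raises the coefficients to the $p$-th power.
\end{proof}

Write $R\Gamma_c(U,\cdot)$ for the $!$-pushforward from the classifying stack of $U$, and similarly for other groups. For a nowhere zero $a\in\BB(S)$, let $\psi_a$ be $\cA$ with $u\in U$ acting by $[a]^{-u}$. For a family $\Pi$, put
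\[
J=(\mathbf V(\Pi)\otimes_{\FF_p}k)^{G_\infty}.
\]
This is the quotient of $\wD^+$ by the maximal ideal of $\wE^+$, so it carries an action of $P/U=\Qp^\times$.

\begin{lemma}\label{lem:whittaker}
There are isomorphisms, compatible with $E$ and with $P/U$,
\[
R\Gamma_c(U,\Pi\otimes_{\FF_p}\psi_a)\cong(\wD^+\otimes\omega^{-1})\otimes_{\wE^+}\cA,
\qquad R\Gamma_c(U,\Pi)\cong J\otimes\omega^{-1},
\]
where $\wE^+\to\cA$ sends $1+\xi$ to $[a]$. Equip the first module with the Frobenius $\diag(p,1)\otimes\varphi$, and descend it by $P/U$ as $a$ varies over the sections with a fixed divisor $x'$. The result is $\VV(\Pi)_{x'}$.
\end{lemma}

\begin{proof}
Put $U_n=p^{-n}\ZZ_p$. A smooth $U$-module is the colimit of its compact inductions from the $U_n$. Thus $R\Gamma_c(U,\cdot)$ is the colimit of the $R\Gamma(U_n,\cdot)$ under corestriction. Each of these is the two-term complex given by a generator minus one. Hence
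\[
R\Gamma_c(U,\Pi\otimes_{\FF_p}\psi_a)\cong
(\Pi\otimes\omega^{-1})\otimes^L_{\FF_p[\xi^{1/p^\infty}]}\cA[-1].
\]
The twist is the character by which the torus acts on $\varinjlim H^1(U_n,\FF_p)$. Now $\Pi=\wD/\wD^+$, the module $\wD^+$ is flat, and $\xi$ is invertible on $\wD$ and nilpotent on $\cA$. This gives the first isomorphism. Replacing $\cA$ by $\FF_p$ gives the second.

The last assertion is Fontaine's description of a Galois module by its $(\varphi,\Gamma)$-module. Indeed, by almost purity, $\wD^+(V)\otimes_{\wE^+}\cO_{C^\flat}\to V\otimes_{\FF_p}\cO_{C^\flat}$ is an almost isomorphism, compatible with Frobenius and with $\GQ$.
\end{proof}

\subsection{Two stratifications}

Let $\Pi_1,\Pi_2$ be two families. We index their attached objects by $1$ and $2$, and put $A_{12}=A_1\wot A_2$, a regular local ring of dimension six. Put
\begin{gather*}
O=\bigl(\cS^1(\Pi_1)\otimes\cS^1(\Pi_2)\otimes(\zeta^{-1}\circ\Nr)\bigr)^\Gamma=(Q_1\circ Q_2)^\vee,\\
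W=\VV(\Pi_1)\otimes\VV(\Pi_2)=(L_1\wot L_2)^\vee,\qquad
I=R\Gamma_c\bigl(\Qp^\times,J_1\otimes J_2\otimes(\zeta\omega)^{-1}\bigr).
\end{gather*}
For $i=1,2$, let $O^{(i)}$ and $W^{(i)}$ denote $O$ and $W$ with $\GQ$ acting through the $i$-th factor only.

\begin{theorem}\label{thm:triangles}
There is a single complex $\cR$ of \'etale sheaves on $T$ which fits, for both $i=1$ and $i=2$, into exact triangles
\[
O^{(i)}_x[-2]\longrightarrow\cR\longrightarrow\cC_i,\qquad
W^{(i)}_x[-1]\longrightarrow\cC_i\longrightarrow\cI_i[-1],
\]
where $\cI_i$ is v-locally constant with value $I$. These triangles are compatible with actions of $E_1$, $E_2$ and $A_{12}$.
\end{theorem}

\begin{proof}
Let $\cH\to T$ be the sheaf of $\Qp$-bilinear maps $\beta:\Qp^2\times\Qp^2\to\BB$ such that the section $\det\beta$ of $\cO(2)$ has divisor $x+\infty$. It is locally closed in $\BB^4_T$. The group $G\times G$ acts by $\beta\mapsto\beta(g_1^{-1}\cdot,g_2^{-1}\cdot)$. Both this action and the action on $\Pi_1\otimes\Pi_2$ factor through
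\[
G'=(G\times G)/\{(z,z^{-1}):z\in\Qp^\times\}.
\]
Let $\cR\in\cD(T)$ be the $!$-pushforward of $\Pi_1\otimes\Pi_2$ along $[\cH/G']\to T$. The rings in the statement act by functoriality.

Fix $i$, and name the two divisors $x_1,x_2$ so that $x_i=x$. View $\beta$ as an injection $\cO^2\to(\cO^2)^\vee(1)$. Its cokernel is a line bundle on $x_1\sqcup x_2$. Let $\cE$ be the preimage of the part supported on $x_1$. This identifies $\cH$ with the moduli of rank two bundles $\cE$ together with injections
\[
\iota_1:\cO^2\to\cE,\qquad\iota_2:\cO^2\to\cE^\vee(1)
\]
whose determinants have divisors $x_1$ and $x_2$. At a geometric point, $\cE$ is $\cO(1/2)$ or $\cO\oplus\cO(1)$. Let $\cH^\circ$ be the open locus of the first kind and $\cH'$ its closed complement. The first triangle will be the excision triangle.

\emph{The open stratum.} On $\cH^\circ$, the bundle $\cE$ is pro-\'etale locally $\cO(1/2)$. The determinant pairing identifies $\cO(1/2)^\vee(1)$ with $\cO(1/2)$, and turns the action of $d\in D^\times$ into that of $d/\Nr(d)$. Thus $\cH^\circ=(\cM_{x_1}\times_T\cM_{x_2})/D^\times$, where $d$ acts by $(d,d/\Nr(d))$. A central $z\in D^\times$ acts as $(z^{-1},z)\in G\times G$ does. Dividing first by $G\times G$, we obtain
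\[
[\cH^\circ/G']\cong[(\PP_{x_1}\times_T\PP_{x_2})/\Gamma],
\]
and the coefficient sheaf becomes $\cF_{\Pi_1}\boxtimes\cF_{\Pi_2}$. By the K\"unneth formula, (F3) and Proposition~\ref{prop:projective}, its pushforward to $[T/\Gamma]$ is
\[
\cS^1(\Pi_1)_{x_1}\otimes\cS^1(\Pi_2)_{x_2}\otimes(\zeta^{-1}\circ\Nr)[-2].
\]
This has no higher $\Gamma$-cohomology, as $\cS^1(\Pi_1)$ is injective over $\Gamma_1$. So the open stratum contributes $O^{(i)}_x[-2]$.

\emph{The closed stratum.} On $\cH'$, the bundle $\cE$ has a Harder-Narasimhan filtration. The composite of $\iota_1$ with the projection to the degree zero quotient kills a unique line $\ell_1\subset\Qp^2$. Similarly $\iota_2$ gives a line $\ell_2$. We obtain an equivariant map $\cH'\to\PP^1(\Qp)^2$. The degree one subbundles of $\cE$ and $\cE^\vee(1)$ are orthogonal. Hence the fibre over $(\Qp e_1,\Qp e_1)$ consists of the $\beta$ with
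\[
(\beta(e_m,e_n))_{m,n}=\begin{pmatrix}0&a\\b&s\end{pmatrix},
\qquad\operatorname{div}a=x_1,\quad\operatorname{div}b=x_2,\quad s\in\BB.
\]
Let $T'\to T$ be the $(\Qp^\times)^2$-torsor of pairs $(a,b)$, and let $B'$ be the image of $B\times B$ in $G'$. Then $[\cH'/G']=[\BB_{T'}/B']$.

The group $B'$ is the semidirect product of $P\times P$ with the group of elements
\[
\gamma_t=(\diag(t,1),\diag(1,t^{-1})),\qquad t\in\Qp^\times.
\]
The matrix $\left(\begin{smallmatrix}t&u\\0&1\end{smallmatrix}\right)$ in the first factor, the same matrix in the second factor, and $\gamma_t$ send $(a,b,s)$ respectively to
\[
(a/t,\ b,\ s-ua/t),\qquad(a,\ b/t,\ s-ub/t),\qquad(a,\ b,\ ts).
\]
On $\Pi_1\otimes\Pi_2$, the element $\gamma_t$ acts as $\zeta(t)^{-1}\diag(t,1)\otimes\diag(t,1)$.

By Lemma~\ref{lem:disc}, the pushforward to $[T'/B']$ is $C_c^\infty(\Qp,\cO^+/p)\otimes_{\FF_p}(\Pi_1\otimes\Pi_2)[-1]$. This is locally a flat discrete module in one degree, so it is determined by the actions given in that lemma. The sequence
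\[
0\longrightarrow C_c^\infty(\Qp^\times,\cO^+/p)\longrightarrow C_c^\infty(\Qp,\cO^+/p)
\xrightarrow{\ \phi\mapsto\phi(0)\ }\cO^+/p\longrightarrow0
\]
is compatible with $B'$ and Frobenius. Pushing it forward to $T$ gives the second triangle. It remains to identify its outer terms.

\emph{The term at $y=0$.} On the quotient, $U\times U$ acts trivially and $\gamma_t$ acts by $\omega(t)$. Locally on $T$, the stack $[T'/B']$ is the classifying stack of $(U\times U)\rtimes\{\gamma_t\}$. By the second isomorphism of Lemma~\ref{lem:whittaker}, this term is locally $I[-1]$. The twist in $I$ is the product $\omega\cdot\omega^{-2}\cdot\zeta^{-1}$.

\emph{The term at $y\ne0$.} The group $P\times P$ fixes each $y$, and the $\gamma_t$ permute the nonzero $y$ simply transitively. Forgetting Frobenius, the kernel is therefore compactly induced from its fibre at $y=1$. On this fibre $U\times U$ acts by $\psi_a\otimes\psi_b$. So the pushforward is
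\[
R\Gamma_c(U,\Pi_1\otimes_{\FF_p}\psi_a)\otimes_{\FF\otimes\cO^+/p}
R\Gamma_c(U,\Pi_2\otimes_{\FF_p}\psi_b)[-1],
\]
descended from $T'$ by the torus of $P\times P$.

To find its Frobenius, note that $\gamma_p$ acts trivially on the pushforward. By Lemma~\ref{lem:disc}, the operator $\gamma_p\circ\varphi$ preserves the fibre at $y=1$. It acts there by the $p$-th power on $\cO^+/p$ and by $\zeta(p)^{-1}\diag(p,1)\otimes\diag(p,1)$ on $\Pi_1\otimes\Pi_2$. The constant $\zeta(p)^{-1}$ can be removed by rescaling by a unit of $\FF\otimes_{\FF_p}k$, by Lang's theorem. Lemma~\ref{lem:whittaker} now identifies this term with
\[
\VV(\Pi_1)_{x_1}\otimes\VV(\Pi_2)_{x_2}[-1]=W^{(i)}_x[-1].
\]
By (F2), all the objects and maps in the two triangles come from complexes of \'etale sheaves.
\end{proof}

\subsection{The comparison maps}

By convention, the unit ideal has infinite height.

\begin{lemma}\label{lem:jacquet}
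The annihilator $\fj\subset A_{12}$ of $H^\bullet(I)$ has height at least four. It is the unit ideal if $\rhobar_1^{\rm ss}\not\cong\rhobar_2^{\rm ss}$.
\end{lemma}

\begin{proof}
The functor $R\Gamma_c(\Qp^\times,\cdot)$ is the cone of $p-1$ on $R\Gamma(\ZZ_p^\times,\cdot)$, where $p$ denotes the group element. So it is a Koszul complex on the $\mu_{p-1}$-invariants, and $\Qp^\times$ acts trivially on its cohomology.

After extension of scalars to $k$, the module $J_i$ becomes the largest subrepresentation of $\mathbf V(\Pi_i)$ on which $\GQ$ acts through its abelianization, with $\Qp^\times$ acting by class field theory. Hence $I=0$ unless there are constituents $\chi_i$ of $\rhobar_i$ with $\chi_1\chi_2=\zeta\omega=\det\rhobar_i$. This proves the second assertion.

The module $J_i^\vee$ is finitely generated over $A_i$. Decompose it according to the residual character of $\Qp^\times$. On each summand, $\Qp^\times$ acts through the deformation ring $\cT\cong\FF[[s_1,s_2]]$ of that character. We describe a quotient $\cZ_i$ of $A_i\wot\cT$ through which the joint action factors. In case (a), the character determines the traces $t(w)$, so we can take $\cZ_i=\cT$.

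In case (b), the largest abelian quotient of $L_i$ is a cyclic $A_i$-module, since $\rhobar_i$ is nonsplit. Modulo its annihilator, $L_i$ is an extension of one character by another. So we can take for $\cZ_i$ the ring which classifies a deformation of the character together with a lift of the extension class, up to scalar. The ratio of the two characters is the universal deformation of $\omega$. By Tate duality and the Euler characteristic formula, its Galois cohomology is computed by a complex $\cT^2\to\cT$ in degrees $1,2$ with cokernel $\FF$. Thus, for a suitable regular system of parameters,
\[
\cZ_i=\cT[[u]]/(s_1+us_2).
\]

It follows that $H^\bullet(I)^\vee$ is finitely generated over $A_{12}$, and is a sum of modules over rings $\cZ_1\wot_\cT\cZ_2$. Each of these rings has dimension two. This is clear unless both families are in case (b). In that case the ring is the quotient of $\FF[[s_2,u,u']]$ by the nonzero element $s_1'+u's_2'$, where $s_1',s_2'$ is a second regular system of parameters of $\cT$. So $H^\bullet(I)^\vee$ has dimension at most two over $A_{12}$.
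\end{proof}

\begin{corollary}\label{cor:kappa}
There are continuous maps
\[
\kappa_1,\kappa_2:Q_1\circ Q_2\longrightarrow L_1\wot L_2,
\]
linear over $E_1$, $E_2$ and $A_{12}$, such that $\kappa_i$ commutes with $\GQ$ acting through the $i$-th factor. Give $\ker\kappa_i$ and $\Coker\kappa_i$ this Galois action. For every $f\in\fj$, multiplication by $f^4$ on $\ker\kappa_1$ factors through $\ker\kappa_2$ by $A_{12}[\GQ]$-linear maps. The same holds for the cokernels.
\end{corollary}

\begin{proof}
Let $k_i$ be the composite $W^{(i)}_x\to H^1(\cC_i)\to O_x^{(i)}$. By Lemma~\ref{lem:ff} it comes from a map of Galois modules, and we let $\kappa_i$ be its dual. The long exact sequences of Theorem~\ref{thm:triangles} give maps
\[
\ker k_i\longrightarrow H^1(\cR),\qquad\Coker k_i\longrightarrow H^2(\cR),
\]
whose kernels and cokernels are subquotients of $H^\bullet(\cI_i)$. These are killed by $f$. So each map has a map in the opposite direction such that both composites equal $f^2$. Since $\cR$ is the same for $i=1$ and $i=2$, we can compose through $H^\bullet(\cR)$. Then we apply Lemma~\ref{lem:ff} and dualize.
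\end{proof}

\section{The multiplicity module}

\subsection{Separating the Galois action}

For a family $\Pi$, put
\[
M=\Hom_{E[\GQ]}(L,Q),\qquad X=M/\fm M.
\]

\begin{proposition}\label{prop:typic}
The evaluation map $L\otimes_AM\to Q$ is an isomorphism. The compact module $M$ is projective and flat over $A$. The module $X$ is nonzero and finitely generated over $\Lambda$, and $\pd X\le2$.
\end{proposition}

\begin{proof}
Every irreducible Galois constituent of $\cS^1(\Pi)$ occurs in the finite-dimensional space $\cS^1(\pi)^{\Gamma_1}$ for some basic $\pi$. So $Q$ and $L$ have only finitely many Galois constituents.

For $\lambda\in k^\times$, let $\mathrm{ur}_\lambda$ be the unramified character sending $p$ to $\lambda$. Consider the four quadratic twists of
\[
\mathrm{ur}_\lambda\oplus\mathrm{ur}_\lambda^{-1}\zeta\omega.
\]
For all but finitely many $\lambda$ they are in case (a) and differ from $\rhobar^{\rm ss}$. Let $Q'$ and $L'$ be the sums of the modules attached to these four families. The basic representations of these families are principal series. By Lemma~\ref{lem:PS}, each Galois constituent of $Q'$ or $L'$ is $\mathrm{ur}_\lambda^{\pm1}$ times a character in a finite set independent of $\lambda$. Choose $\lambda$ so that none of these constituents occurs in $Q$ or $L$.

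Apply Corollary~\ref{cor:kappa} to $\Pi$ and each of the four families, with $f=1$. The kernels of $\kappa_1$ and $\kappa_2$ have no Galois constituent in common, so $\ker\kappa_1=0$. In the same way $\Coker\kappa_1=0$. We obtain an isomorphism
\begin{equation}\label{eq:test}
Q\circ Q'\cong L\wot L',
\end{equation}
equivariant for $E[\GQ]$ acting on the first factors. In particular $Q$ and $Q'$ are nonzero. The module $Q'$ satisfies the hypothesis of Lemma~\ref{lem:detect}, and the functor $(\cdot)\circ Q'$ is exact and commutes with products.

Represent $Q\otimes^L_A\FF$ by free $\Lambda$-modules $F_2\to F_1\to F_0$, as in Proposition~\ref{prop:projective}. Its homology $H_2$ vanishes because $\cS^3=0$. By \eqref{eq:test},
\[
H_1\circ Q'=\Tor_1^A(L\wot L',\FF)=0.
\]
Also $H_1$ embeds in the $\Lambda$-module $F_1/F_2$, which has projective dimension at most one. The proof of Lemma~\ref{lem:detect} uses only the $\Lambda$-structure of $Y$, so it gives $H_1=0$. Hence $Q$ is flat over $A$.

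The module $M$ is the kernel of a map between products of copies of $Q$, so $\pd M\le1$. By \eqref{eq:test} and Proposition~\ref{prop:family}(2),
\[
M\circ Q'=\Hom_{E[\GQ]}(L,L\wot L')=A\wot L'.
\]
So the evaluation map becomes an isomorphism after applying $(\cdot)\circ Q'$. By Lemma~\ref{lem:detect}, it is injective. Its cokernel then has projective dimension at most two, and vanishes by the same lemma. Thus $Q$ is a finite direct sum of copies of $M$, and the remaining assertions follow from those for $Q$.
\end{proof}

\begin{corollary}\label{cor:functor}
Let $\pi$ be a representation of finite length in the block of $\Pi$ in case (a), or let $\pi=\Pi[\fm]$ in case (b). Then $\cS^i(\pi)=0$ for $i\ne1$, and there is a $\GQ\times D^\times$-isomorphism
\[
\cS^1(\pi)^\vee\cong\VV(\pi)^\vee\otimes_AM.
\]
\end{corollary}

\begin{proof}
There is a resolution $\pi\to\Pi^\bullet$ by finite sums of copies of $\Pi$, whose differentials are matrices over $E$. In case (a), this holds because the block is dual to the category of compact modules over the noetherian ring $E$. In case (b), we take the Koszul complex. By Propositions~\ref{prop:projective} and \ref{prop:typic}, the dual of $R\cS(\pi)[1]$ is $\VV(\Pi^\bullet)^\vee\otimes_AM$. The result follows since $\VV$ is exact and $M$ is flat.
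\end{proof}

\subsection{The ideal of the diagonal}

Let $\Pi_1,\Pi_2$ be two families. If they are the same, put $\fd=\ker(A\wot A\to A)$. Otherwise put $\fd=A_{12}$.

\begin{lemma}\label{lem:diagonal}
Let $Y_1,Y_2$ be compact $A_{12}$-modules. Every $A_{12}[\GQ]$-linear map $L_1\otimes_{A_1}Y_1\to L_2\otimes_{A_2}Y_2$ is killed by $\fd$.
\end{lemma}

\begin{proof}
Such a map commutes with $w+d(w)w^{-1}$, so it is killed by $t_1(w)-t_2(w)$ for all $w\in\GQ$. These elements generate $\fd$, unless both families are in case (b) and $\rhobar_1^{\rm ss}\cong\rhobar_2^{\rm ss}$.

In that remaining case, let $N$ be the module of Galois coinvariants of $L_1\wot\Hom_{A_2}(L_2,A_2)$. The maps in question correspond to the elements of $\Hom(N,\Hom(Y_1,Y_2))$, so it is enough to show that $\fd N=0$. The fibre of $N$ at the closed point is dual to $\Hom_{\GQ}(L_1/\fm_1,L_2/\fm_2)$. If $\rhobar_1\not\cong\rhobar_2$, this is zero, and so is $N$. If $\rhobar_1\cong\rhobar_2$, then $N$ is cyclic, say $N=A_{12}/\mathfrak a$. The tautological map $L_1\to L_2\otimes_{A_2}N$ identifies the two deformations over $A_{12}/\mathfrak a$. By universality, $\fd\subset\mathfrak a$.
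\end{proof}

The Koszul complex of $M_i$ over $A_i$ is a projective resolution of $X_i$. Therefore
\begin{equation}\label{eq:tor}
\Tor_j^{A_{12}}(M_1\circ M_2,\FF)\cong\Tor_j^\Gamma(X_1,X_2).
\end{equation}

\begin{proposition}\label{prop:kernel}
The $A_{12}$-module $M_1\circ M_2$ is isomorphic to $A_{12}$ or to $\fd$.
\end{proposition}

\begin{proof}
We use the following fact. A compact $A_{12}$-module of projective dimension at most $m$ has no nonzero element killed by an ideal $\mathfrak a$ of height greater than $m$. This follows by dimension shifting from $\Ext^j(A_{12}/\mathfrak a,A_{12})=0$ for $j\le m$.

Put $\cK=M_1\circ M_2$. By \eqref{eq:tor} and $\pd X_1\le2$, its projective dimension over $A_{12}$ is at most two. By Proposition~\ref{prop:typic}, the maps of Corollary~\ref{cor:kappa} take the form
\[
\kappa_i:L_1\otimes_{A_1}\cK\otimes_{A_2}L_2\longrightarrow L_1\wot L_2.
\]
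Since $\End_{E_i[\GQ]}(L_i)=A_i$, the map $\kappa_i$ is the identity of $L_i$ tensored with a map of $A_{12}$-modules. So its kernel and cokernel are of the form $L_i\otimes_{A_i}Y_i$. Let $\fj'$ be the ideal generated by the fourth powers of the elements of $\fj$. It has height at least four. By Corollary~\ref{cor:kappa} and Lemma~\ref{lem:diagonal}, the ideal $\fj'\fd$ kills the kernel and the cokernel of $\kappa_1$.

Choose bases of $L_1$ and $L_2$, so that $\kappa_1$ is a map $\cK^n\to A_{12}^n$. As $\fj'\fd$ has height at least three, $\kappa_1$ is injective. So $\cK$ is finitely generated and torsion-free, and $Z=\Coker\kappa_1$ has projective dimension at most three. The submodule $\fd Z$ is killed by $\fj'$, hence is zero.

In particular $\kappa_1$ is an isomorphism in codimension one, so it induces an isomorphism of double duals. Thus the double dual of $\cK$ is free of rank one. We may regard $\cK$ as an ideal, and then $Z\cong(A_{12}/\cK)^n$. This gives $\fd\subset\cK$. If the inclusion is strict, then $\cK$ has height at least four, because $\fd$ is then a prime of height three. Since $\cK$ kills $Z$, this forces $Z=0$ and $\cK=A_{12}$.
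\end{proof}

\begin{proposition}\label{prop:selfdual}
For every family, $M\circ M\cong\ker(A\wot A\to A)$. The module $X$ is Cohen-Macaulay of grade $2$, and $X^*\cong X$.
\end{proposition}

\begin{proof}
Let $\pi$ be basic for $\Pi$. Let $\Pi'$ be a family for which $\pi^*$ is basic, with modules $M'$ and $X'$. By Corollary~\ref{cor:functor}, $\cS^1(\pi)^\vee\cong X^n$ and $\cS^1(\pi^*)^\vee\cong X'^{\,n'}$, where $n=\dim\VV(\pi)$ and $n'=\dim\VV(\pi^*)$. By (D2), $X$ is Cohen-Macaulay of grade $2$ and $(X^*)^n\cong X'^{\,n'}$. Now \eqref{eq:hom-tensor} gives
\[
\End(X)^n\cong\Tor_2^\Gamma(X^*,X)^n\cong\Tor_2^\Gamma(X',X)^{n'}.
\]
This is nonzero, so $M'\circ M$ is not free, by \eqref{eq:tor}. By Proposition~\ref{prop:kernel}, we have $\Pi'=\Pi$ and $M\circ M\cong\fd$.

It follows that $n'=n$ and $\Tor_2^\Gamma(X,X)=\FF$, so $\End(X)=\FF$. The direct summand $X^*$ of $X^n$ is therefore a sum of copies of $X$. Since $(X^*)^n\cong X^n$, it is a single copy.
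\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm:ext}
\begin{enumerate}
\item For every family, the exact functor $Y\mapsto Y\otimes_AM$ induces isomorphisms
\[
\Ext^i_A(\FF,\FF)\xrightarrow{\ \sim\ }\Ext^i_{D^\times,\zeta}(X,X)\qquad(i\le2),
\]
and $\Ext^i_{D^\times,\zeta}(X,X)=0$ for $i\ge3$.
\item For two different families, $\Ext^i_{D^\times,\zeta}(X_1,X_2)$ is one-dimensional for $i=2$ and zero otherwise.
\end{enumerate}
\end{theorem}

\begin{proof}
For different families, $M_1\circ M_2$ is free of rank one. So (2) follows from \eqref{eq:hom-tensor}, \eqref{eq:tor} and $X_1^*\cong X_1$.

For (1), reduce the sequence $0\to\fd\to A\wot A\to A\to0$ modulo the maximal ideal of the first factor. All three terms are flat over that factor, so we obtain $X\circ M\cong\fm$. Thus $R\Hom(X,M)\cong\fm[-2]$ by \eqref{eq:hom-tensor}. The functor in the statement gives a morphism in the derived category of $A$-modules
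\[
c:\FF[-3]\cong R\Hom_A(\FF,A)\longrightarrow R\Hom(X,M)\cong\fm[-2].
\]
Using the Koszul resolution in the second variable, we see that $c\otimes_A^L\FF$ is the natural map $R\Hom_A(\FF,\FF)\to R\Hom(X,X)$. This map preserves the identity, so $c\ne0$.

The space $\Ext^1_A(\FF,\fm)$ is one-dimensional, spanned by the class of $0\to\fm\to A\to\FF\to0$. Hence, up to a nonzero scalar, the map on $\Ext^i$ is the connecting map
\[
\Tor^A_{3-i}(\FF,\FF)\longrightarrow\Tor^A_{2-i}(\fm,\FF).
\]
It is bijective for $i\le2$, and its target is zero for $i\ge3$.
\end{proof}

\section{Deformations}

We recall the set-up of \cite[\S3]{Pas13} and \cite[\S6]{Tan26}, which needs only $\End(X)=\FF$ and $\dim\Ext^1(X,X)<\infty$. Let $\cC_X(\cO)$ be the category of compact $\cO$-modules with a continuous $D^\times$-action and central character $\widetilde\zeta^{-1}$ which are finite successive extensions of $X$. It is equivalent to the category of finite-length modules over a local pseudocompact $\cO$-algebra $R_X$, with $X$ corresponding to $\FF$. The ring $R_X$ is the universal deformation ring: deformations of $X$ to a local artinian $\cO$-algebra, commutative or not, correspond to conjugacy classes of homomorphisms from $R_X$.

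\begin{theorem}\label{thm:deformation}
For the family of an unobstructed $\rhobar$, we have $R_X\cong R_{\rhobar}$.
\end{theorem}

\begin{proof}
Consider the functor $Y\mapsto Y\otimes_AM$ on $A$-modules of finite length. By Theorem~\ref{thm:ext}(1) and the five lemma, it is bijective on $\Hom$ and $\Ext^1$ and injective on $\Ext^2$. It is therefore an equivalence onto the objects of $\cC_X(\cO)$ killed by $\varpi$. This identifies $R_X/\varpi$ with $A$.

Put $R=R_{\rhobar}$. For an $R$-module $Y$ of finite length, consider
\[
\cS^1\bigl((Y\otimes_R\widetilde N)^\vee\bigr)^\vee.
\]
This is an exact functor of $Y$ with values in $\cC_X(\cO)$, by the flatness of $\widetilde N$ and Corollary~\ref{cor:functor}. Composed with the equivalence above, it has the form $Y\mapsto Y\otimes_R\widetilde L$. Here $\widetilde L$ is a finite free $R$-module with commuting $R$-linear actions of $R_X$, $\widetilde E$ and $\GQ$. By Proposition~\ref{prop:typic}, $\widetilde L/\varpi\cong L$, and $R_X/\varpi=A$ acts on it by scalars.

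The submodule $\End_{\widetilde E[\GQ]}(\widetilde L)$ of $\End_R(\widetilde L)$ is $\varpi$-saturated and contains $R$. Its reduction modulo $\varpi$ embeds in $\End_{E[\GQ]}(L)=A$. By Nakayama's lemma it equals $R$. So the action of $R_X$ gives a continuous homomorphism $R_X\to R$ which is an isomorphism modulo $\varpi$. It is surjective by completeness. Since $R$ is flat over $\cO$, the kernel is equal to $\varpi$ times itself, and hence is zero.
\end{proof}

\section{Application to the mod \texorpdfstring{$p$}{p} Jacquet-Langlands correspondence}

\begin{theorem}\label{thm:JL}
Let $\rhobar$ be unobstructed and let $X$ be the module attached to its family. Then Theorems~\ref{thm:main} and \ref{thm:main-def} hold with $\JL(\rhobar)=X^\vee$.
\end{theorem}

\begin{proof}
Corollary~\ref{cor:functor} applies to $\pi(\rhobar)$, and $\VV(\pi(\rhobar))=\rhobar(-1)$. The ideal $\fm$ kills this space. In case (b) this is clear. In case (a), the Cayley-Hamilton theorem shows that each $t(w)$ acts by its image in $\FF$. Hence
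\[
\cS^1(\pi(\rhobar))\cong\rhobar(-1)\boxtimes X^\vee,\qquad\cS^i(\pi(\rhobar))=0\quad(i\ne1).
\]
Since $\End(X)=\FF$, any representation satisfying \eqref{eq:JL} is isomorphic to $X^\vee$. So $X^\vee$ is the representation of \cite{HW24b,Tan26} wherever that one is defined by \eqref{eq:JL}. Together with Proposition~\ref{prop:selfdual}, this proves Theorem~\ref{thm:main}(1).

An exact functor respects Yoneda products, and $\Ext_A^\bullet(\FF,\FF)=\bigwedge^\bullet\ft$. So Theorem~\ref{thm:ext}(1) identifies the Yoneda algebra of $X$ with $\bigwedge^\bullet\ft/\bigwedge^3\ft$. This algebra is isomorphic to its opposite, and Pontryagin duality gives Theorem~\ref{thm:main}(2). Part (3) is the dual of Theorem~\ref{thm:ext}(2). Finally $R_{\JL(\rhobar),\widetilde\zeta}=R_X$ by definition, so Theorem~\ref{thm:main-def} is Theorem~\ref{thm:deformation}.
\end{proof}

\end{document}
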